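\documentclass{amsproc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defin}[teo]{Definition}
\newtheorem{ex}[teo]{Example}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathcal{A}}
\def\K{\mathcal{K}}
\def\Lop{\mathcal{L}}
\def\Pk{\mathcal{P}_k^+}
\def\e{\varepsilon}
\def\de{\partial}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[Degenerate Bellman operators]{Harnack inequality and optimal H\"older exponent\\ for degenerate Bellman operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Abstract}
We determine which maxima of second order operators with constant, possibly degenerate, coefficients satisfy an invariant Harnack inequality, and we identify the optimal interior H\"older exponent of their solutions. The estimates persist under measurable perturbations of Cordes-Landis type. The proof uses a Riesz-type potential as a barrier. As applications, we answer a question of Birindelli, Galise and Ishii on truncated Laplacians, and we find the exact regularity for the equations of Harvey and Lawson in the special Lagrangian, associative, coassociative and Cayley geometries.

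\section{Introduction}

Bellman operators come from the optimal control of diffusions, and they also govern the potential theories that Harvey and Lawson attach to calibrated geometries \cite{HL2,HL3}. Let $\A$ be a non-empty compact set of non-negative definite symmetric $n\times n$ matrices, $n\geq2$. We study
\begin{equation}\label{bell}
F(D^2w)=\max_{A\in\A}\Lop_Aw,\qquad\Lop_A=\sum_{i,j=1}^na_{ij}\de_{ij}.
\end{equation}
If all the matrices are positive definite, the Harnack inequality and a H\"older estimate hold by Krylov and Safonov \cite{KS}. If some are singular, these may or may not survive. The solutions of $\lambda_{\max}(D^2w)=0$ are concave, hence locally Lipschitz. The same equation for the complex Hessian in $\C^2$ has the solutions $\min\{1,-\e\log|z_1|\}$, which have no common modulus of continuity. Our purpose is to decide the question for every $\A$.

There is an evident obstruction. We call $u\in L^1_{loc}$ \emph{$\A$-subharmonic} if $\Lop_Au\geq0$ in the sense of distributions for every $A\in\A$. A \emph{profile of degree} $p\in(0,1]$ is a non-zero element $\phi\geq0$ of $L^\infty_{loc}(\R^n)$ which is $\A$-subharmonic, positively homogeneous of degree $p$, and invariant under translations along the range of some $A\in\A$. The mollifications of $-\phi$ then solve $F(D^2w)=0$. We put
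\begin{equation}\label{beta}
\beta=\beta(\A)=\inf\{p\,:\,\mbox{there is a profile of degree }p\},
\end{equation}
with $\beta=1$ if there are no profiles. We will see that this is the only obstruction, even for the viscosity solutions of
\begin{equation}\label{CL}
|F(D^2w)|\leq\eta\|D^2w\|+b|Dw|+f,
\end{equation}
where $\eta,b,f\geq0$ are constants and $\|\cdot\|$ is the operator norm. This class contains the continuous viscosity solutions of
$$\sup_\alpha\left\{\Tr(a^\alpha(x)D^2w)+\langle b^\alpha(x),Dw\rangle-f^\alpha(x)\right\}=0$$
whenever $|b^\alpha|\leq b$, $|f^\alpha|\leq f$, and each set $\{a^\alpha(x)\}_\alpha$ is within Hausdorff distance $\eta$ of $\A$ in the trace norm. No continuity in $x$ is required. The smallness of $\eta$ plays the role of a Cordes-Landis condition.

For degenerate Bellman equations, Krylov's theory \cite{K} derives regularity from that of the data and of the boundary. Purely interior estimates are known under special structures. This is the case for the $k$-Hessian equations \cite{Tr,TW}, and for combinations of eigenvalues of the Hessian in which both the smallest and the largest appear \cite{FV,BHPR}. We know of no general criterion. A test case is the truncated Laplacian $\Pk$, the sum of the $k$ largest eigenvalues of the Hessian. Birindelli, Galise and Ishii \cite{BGI} proved Lipschitz estimates and the existence of a principal eigenfunction for $k=1$. They left H\"older and Lipschitz regularity open for $1<k<n$.

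We take our approach from Tralli's proof of the critical density property in H-type groups \cite{T}, which builds on Guti\'errez and Tournier \cite{GT} and on Landis \cite{L}. There the Aleksandrov estimate is replaced by a barrier $h$, the potential of a level set of the solution with respect to a singular but integrable kernel. One has $\Lop_Ah\geq c>0$ on that set for all admissible $A$ at once, and the maximum principle, with an auxiliary polynomial, does the rest. The sign of $\Lop_Ah$ is supplied in \cite{T} by the Landis condition, which is unavailable for singular matrices. We therefore take the potential of the solution itself. The convexity of $F$ then gives $\Lop_Ah\geq0$, and we prove that $\Lop_Ah$ is large wherever the solution has a large increment.

Averages of a solution were used as comparison functions, together with a reduction of dimension, in the Liouville theorem of Dinew and Ko{\l}odziej \cite{DK}, and our main Lemma is indebted to this idea. Further Liouville theorems for degenerate Hessian equations are in \cite{Sz,FMW}, and averages at several scales appear in \cite{JLZ}. Our main result is the following.

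\begin{teo}\label{main}
\emph{(a)} Let $0<\gamma<\beta(\A)$. There are $\eta>0$ and $C$, depending only on $\A$ and $\gamma$, with the following property. If $w$ is a continuous viscosity solution of \eqref{CL} in $B_{2R}$ and $bR\leq1$, then
\begin{equation}\label{holder}
|w(x)-w(y)|\leq C\left(\frac{|x-y|}{R}\right)^\gamma\Big(\sup_{B_{2R}}|w|+R^2f\Big)\qquad\forall\,x,y\in B_R.
\end{equation}
If in addition $w\geq0$, then
\begin{equation}\label{harnack}
\sup_{B_R}w\leq C\Big(\inf_{B_R}w+R^2f\Big).
\end{equation}
\emph{(b)} If $\beta(\A)<\gamma\leq1$, then \eqref{holder} fails for the smooth solutions of $F(D^2w)=0$. If $\beta(\A)=0$, then \eqref{harnack} fails for them too, and those with $|w|\leq1$ in $B_2$ are not equicontinuous in $B_1$.
\end{teo}

\noindent Thus the Harnack inequality holds if and only if $\beta(\A)>0$, and $\beta(\A)$ is the supremum of the admissible H\"older exponents. For the truncated Laplacians $\beta=1$. For the special Lagrangian planes of $\C^m$ it is $\frac{m-2}{m-1}$. For the associative, coassociative and Cayley planes it is $\frac12$, $\frac12$ and $\frac23$. In these examples we also reach the endpoint $\gamma=\beta$ for the unperturbed equation, provided $\beta>0$.

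Section \ref{defprel} fixes the definitions, states an estimate for a subsolution lying below a supersolution, and derives Theorem \ref{main} from it. Section \ref{mais} contains the barrier and the proof of that estimate. The applications are in Section \ref{excom}.

\section{Definitions and preliminaries}\label{defprel}

We write $B_r=B_r(0)$. We fix a radial function $0\leq\zeta\in C_0^\infty(B_1)$ with integral $1$ which is positive on $\overline B_{1/2}$, and we set $\zeta_s=s^{-n}\zeta(\cdot/s)$ and $u_s=\zeta_s*u$. For viscosity solutions we refer to \cite{CIL}.

\begin{defin}\label{class}
A function $w\in C(\Omega)$ belongs to $\K(\Omega;\eta,b,f)$, that is, it solves \eqref{CL}, if for every $\psi\in C^2$ we have
\begin{align*}
F(D^2\psi)&\geq-\eta\|D^2\psi\|-b|D\psi|-f&&\mbox{at the local maxima of }w-\psi,\\
F(D^2\psi)&\leq\eta\|D^2\psi\|+b|D\psi|+f&&\mbox{at the local minima of }w-\psi.
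\end{align*}
An upper (lower) semicontinuous function satisfying the first (second) condition with $\eta=b=f=0$ is called a subsolution (supersolution).
\end{defin}

The $\A$-subharmonic functions are stable under $L^1_{loc}$ limits and under convolution with non-negative kernels. They are also stable under finite maxima, as one sees by mollifying and using a smooth convex approximation of the maximum. If $w$ is a bounded supersolution, then $-w$ is $\A$-subharmonic. Indeed, the inf-convolutions of $w$ are semiconcave supersolutions, so they satisfy $\Lop_A\leq0$ almost everywhere and in distributions, and they increase to $w$.

If the matrices of $\A$ have a common null vector $e$, then $|\langle x,e\rangle|^p$ is a profile for every $p$, and $\beta=0$. Hence, when $\beta>0$, some convex combination of elements of $\A$ is positive definite. A linear change of variables preserves $\beta$, and up to a covering argument it affects only the constants in Theorem \ref{main}. In proving part (a) we may therefore assume that
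\begin{equation}\label{norm}
\mbox{the identity belongs to the convex hull of }\A.
\end{equation}
Then $F(M)\geq\Tr M$. In particular $\A$-subharmonic functions are subharmonic and supersolutions are superharmonic.

The following theorem will be proved in Section \ref{mais}. It involves two semicontinuous functions, and for this reason it applies to limits of solutions for which no compactness is known in advance.

\begin{teo}\label{two}
Assume \eqref{norm} and $0<\gamma<\beta$. Let $v$ be a subsolution and $w$ a supersolution in $B_2$, with $-1\leq v\leq w\leq1$. Then
$$v(0)-w(z)\leq C|z|^\gamma\qquad\mbox{for }|z|\leq\tfrac12,$$
where $C$ depends only on $\A$ and $\gamma$.
\end{teo}

We pass to \eqref{CL} by a scaling argument in the manner of Simon \cite{Si}, combined with the half-relaxed limits of Barles and Perthame (\cite{CIL}, Section 6).

\begin{proof}[Proof of Theorem \ref{main}]
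\emph{The H\"older estimate.} By scaling and covering, it is enough to find $\eta$ and $C$ such that, for every $w\in\K(B_2;\eta,1,1)$ with $|w|\leq1$ and every $\tau>0$,
\begin{equation}\label{tau}
(1-|x|)^\gamma\big(w(x)-w(y)-\tau\big)\leq C|x-y|^\gamma\qquad\forall\,x,y\in\overline B_1.
\end{equation}
For given $w$ and $\tau$ the best constant in \eqref{tau} is finite, and it is attained when positive, because the left side is non-positive near the diagonal.

Suppose that the assertion is false. Then there are $w_j\in\K(B_2;\frac1j,1,1)$ with $|w_j|\leq1$, and $\tau_j>0$, whose best constants $L_j$ tend to infinity. Let $L_j$ be attained at $x_j\neq y_j$, and put $r_j=|x_j-y_j|$ and $d_j=1-|x_j|$. We have
$$m_j:=w_j(x_j)-w_j(y_j)-\tau_j=L_j(r_j/d_j)^\gamma\leq2.$$
Hence $r_j/d_j\to0$ and $r_j^2/m_j=r_j^{2-\gamma}d_j^\gamma/L_j\to0$. The functions
$$V_j(x)=\frac{w_j(x_j+r_jx)-w_j(x_j)}{m_j},\qquad W_j=V_j+\frac{\tau_j}{m_j}$$
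belong to $\K(B_{d_j/r_j};\frac1j,r_j,r_j^2/m_j)$. They satisfy $V_j(0)=0$ and $W_j(e_j)=-1$, where $e_j=(y_j-x_j)/r_j$. We may assume that $e_j\to e$.

Fix $R\geq2$. For large $j$ the definition of $L_j$ gives
\begin{equation}\label{order}
V_j(x)-W_j(y)\leq\Big(1-\frac{r_j|x|}{d_j}\Big)^{-\gamma}|x-y|^\gamma\leq2|x-y|^\gamma\qquad\forall\,x,y\in B_{2R}.
\end{equation}
Taking $y=e_j$, and then $x=0$, we get $V_j\leq S$ and $W_j\geq-S$ in $B_{2R}$, with $S=6R^\gamma$. So the bound $2|x-y|^\gamma$ in \eqref{order} also holds for the truncations $\max\{V_j,-S\}$ and $\min\{W_j,S\}$. Let $v$ be the upper half-relaxed limit of the former and $w$ the lower half-relaxed limit of the latter. By stability, $v$ is a subsolution and $w$ is a supersolution. Moreover $-S\leq v\leq w\leq S$, $v(0)\geq0$ and $w(e)\leq-1$. Theorem \ref{two}, rescaled and used with an exponent $\gamma'\in(\gamma,\beta)$, yields
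$$1\leq v(0)-w(e)\leq CSR^{-\gamma'}=6CR^{\gamma-\gamma'}.$$
This is false for large $R$, and \eqref{holder} is proved.

\emph{The Harnack inequality.} We may assume $\eta\leq\frac12$. By scaling and chaining, it suffices to show that $w(0)\leq C(w(y)+f)$ when $|y|\leq1$ and $0\leq w\in\K(B_5;\eta,1,f)$. Put $q=2n+5$ and let $x_0$ maximize $(1-|x|)^qw(x)$ on $\overline B_1$. Set $m=w(x_0)$ and $d=(1-|x_0|)/2$, so that $w(0)\leq(2d)^qm$. We may suppose that $w(0)>0$ and $m>f$. Since $w\leq2^qm$ in $B_d(x_0)$, estimate \eqref{holder} gives $w\geq m/2$ on $\overline B_\rho(x_0)$, where $\rho=cd$ and $c\in(0,1)$ is structural.

For $\rho\leq|x-x_0|\leq3$, the function $\psi=|x-x_0|^{-q}-3^{-q}$ satisfies
$$\Delta\psi-\tfrac12\|D^2\psi\|-|D\psi|\geq q|x-x_0|^{-q-2}\Big(\frac{q+1}2-n-2\Big)\geq3^{-q-2}.$$
Put $a=\rho^qm/2$, so that $w\geq a\psi$ on the boundary of this annulus. Either $a\leq3^{q+2}f$, or $w-a\psi$ has no interior local minimum by \eqref{norm} and Definition \ref{class}. In the second case $w\geq a\psi$ in the annulus, and so $w(y)\geq(2^{-q}-3^{-q})a$; this also holds if $y\in B_\rho(x_0)$. In both cases $w(0)\leq Ca\leq C(w(y)+f)$.

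\emph{Part} (b). Let $\phi$ be a profile of degree $p$, invariant along the range of $A$. Then $\Lop_B\phi_s\geq0$ for all $B\in\A$ and $\Lop_A\phi_s=0$. Hence $-\phi_s$ is a smooth solution of $F(D^2w)=0$. We normalize $\phi$ so that its essential supremum in $B_3$ is $1$.

Suppose that the smooth solutions bounded by $1$ in $B_2$ have a common modulus of continuity $\omega$ in $B_1$. Letting $s\to0$, we find that $\phi$ is continuous and that $(r/3)^p\leq\omega(r)$ for $r<1$. If $\omega(r)=Cr^\gamma$ this forces $p\geq\gamma$. For any $\omega$ it bounds $p$ away from zero. Finally, \eqref{harnack} applied to $w-\inf_{B_{2R}}w$ gives $\operatorname{osc}_{B_R}w\leq(1-\frac1C)\operatorname{osc}_{B_{2R}}w$, and hence a common modulus. So \eqref{harnack} implies $\beta>0$.
\end{proof}

\section{The main Lemma}\label{mais}

Throughout this section we assume \eqref{norm}. For $0<\gamma\leq1$ we consider the truncated Riesz-type kernel
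$$G_\gamma(y)=\int_0^1s^{1-\gamma}\zeta_s(y)\,ds.$$
It is non-negative and supported in $B_1$, and its integral is $1/(2-\gamma)\leq1$. If $|y|\leq s\leq\frac14$, integration over $(2s,4s)$ shows that $G_\gamma(y)\geq cs^{2-\gamma-n}$. Therefore, for a smooth $\A$-subharmonic function $u$ and any $A\in\A$,
\begin{equation}\label{mass}
0\leq\int_{B_s(x)}\Lop_Au\leq Cs^{n-2+\gamma}\,\Lop_A(G_\gamma*u)(x)\qquad\mbox{for }s\leq\tfrac14.
\end{equation}
The next statement is the analogue of Lemma 3.1 in \cite{T}. The restriction $\gamma<\beta$ enters the proof of Theorem \ref{two} only through it.

\begin{lem}\label{BAR}
Let $0<\gamma<\beta$. Let $u$ be smooth and $\A$-subharmonic near $\overline B_1(x)$, and put $h=G_\gamma*u$. Then, for every $A\in\A$ and every $|z|\leq\frac12$,
\begin{equation}\label{bar}
u(x+z)-u(x)\leq C_0|z|^\gamma\Big(\sup_{B_1(x)}|u|+\Lop_Ah(x)\Big),
\end{equation}
where $C_0$ depends only on $\A$ and $\gamma$.
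\end{lem}

\begin{proof}
We may assume $x=0$ and $u(0)=0$. Put
$$N=\sup_{0<r\leq1}\frac{r^{-\gamma}}{|B_r|}\int_{B_r}|u|.$$
This supremum is attained, since $u$ is smooth and $\gamma<1$. The sub-mean value inequality on $B_{|z|}(z)\subset B_{2|z|}$ gives
\begin{equation}\label{sub}
u(z)\leq2^{n+1}N|z|^\gamma\qquad\mbox{for }|z|\leq\tfrac12.
\end{equation}
So we have to prove that $N\leq C(\sup_{B_1}|u|+\Lop_Ah(0))$.

If this fails, there are functions $u^j$ as above, with potentials $h^j$, and matrices $A_j\to A\in\A$, such that
$$N_j=1\qquad\mbox{and}\qquad\sup_{B_1}|u^j|+\Lop_{A_j}h^j(0)\to0.$$
Let $N_j$ be attained at the radius $r_j$. Then $r_j^\gamma\leq\sup_{B_1}|u^j|\to0$. We rescale by setting $U^j(y)=r_j^{-\gamma}u^j(r_jy)$. The mean of $|U^j|$ over $B_R$ is at most $R^\gamma$ for $R\leq1/r_j$, and it equals $1$ for $R=1$. For fixed $R$, estimate \eqref{mass} gives
$$0\leq\int_{B_R}\Lop_{A_j}U^j=r_j^{2-\gamma-n}\int_{B_{Rr_j}}\Lop_{A_j}u^j\leq CR^{n-2+\gamma}\Lop_{A_j}h^j(0)\to0.$$
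A sequence of subharmonic functions which is bounded in $L^1_{loc}$ is precompact in $L^1_{loc}$. Thus a subsequence converges to an $\A$-subharmonic function $U$ on $\R^n$, and by \eqref{sub}
$$\Lop_AU=0,\qquad U(y)\leq2^{n+1}|y|^\gamma\quad\mbox{a.e.}$$
Moreover $\int_{B_1}|U|=|B_1|$, while $\int_{B_1}U\geq0$ because $U^j(0)=0$. Hence $U^+\not\equiv0$.

Let $V$ be the range of $A$. On each affine subspace $y+V$, the operator $\Lop_A$ is elliptic with constant coefficients. The mollification $U_s$ is annihilated by it and is bounded above by a function of sublinear growth. By the classical Liouville theorem $U_s$ is constant on $y+V$. Therefore $U$ is invariant along $V$. We now define
$$\phi(y)=\sup\left\{t^{-\gamma}U^+(ty)\,:\,t\in\mathbb{Q},\ t>0\right\}.$$
We have $U^+\leq\phi\leq2^{n+1}|y|^\gamma$ almost everywhere. Being an increasing limit of finite maxima, $\phi$ is $\A$-subharmonic, and it is invariant along $V$. It is homogeneous of degree $\gamma$ under rational dilations, hence under all dilations by their continuity in $L^1_{loc}$. Thus $\phi$ is a profile of degree $\gamma<\beta$, against \eqref{beta}.
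\end{proof}

We now use $h$ as in \cite{T}, on a level set of the increment and together with an auxiliary polynomial.

\begin{proof}[Proof of Theorem \ref{two}]
We first reduce to a smooth $w$. The mollification $w_s$ is a smooth supersolution, and $w_s\leq w$. By semicontinuity, $\e_s=\max_{\overline B_{3/2}}(v-w_s)^+$ tends to $0$ as $s\to0$. It is enough to prove the estimate for $w_s+\e_s$ and then let $s\to0$. So we assume that $w$ is smooth near $\overline B_{3/2}$, and that $v\leq w$ and $|w|\leq2$ on this ball.

Fix $0<|z|\leq\frac12$ and put $g(x)=v(x)-w(x+z)\leq3$. Let $M$ be the maximum of $(1-|x|)^\gamma g^+(x)$ on $\overline B_1$, attained at $x_0$. Since $g(0)\leq M$, we want to prove that $M\leq C|z|^\gamma$. Suppose $M>0$, and set $m=g(x_0)$ and $\rho=(1-|x_0|)/4$. Then
$$M=(4\rho)^\gamma m\qquad\mbox{and}\qquad g\leq2m\quad\mbox{on }\overline B_\rho(x_0).$$
If $|z|>\rho/2$ we are done. Otherwise we pass to the variable $\xi=(x-x_0)/\rho$, keeping the names of the functions. They are defined near $\overline B_2$, and $g(\xi)=v(\xi)-w(\xi+z')$ with $z'=z/\rho$. Put
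$$t=|z'|^\gamma,\qquad T=\max_{A\in\A}\Tr A,\qquad K=32C_0T.$$
It suffices to show that $m\leq8(C_0+K)t$, so let us assume the contrary.

Let $u=-w$ and $h=G_\gamma*u$, so that $|h|\leq2$ on $\overline B_1$. Consider the set $O=\{\xi\in B_1\,:\,g(\xi)>m/2\}$. Since $v\leq w$, Lemma \ref{BAR} gives
$$\frac m2<u(\xi+z')-u(\xi)\leq C_0t\big(2+\Lop_Ah(\xi)\big)\qquad\mbox{for }\xi\in O.$$
As $m>8C_0t$, we deduce
\begin{equation}\label{compop}
\Lop_Ah\geq\frac{m}{4C_0t}\qquad\mbox{in }O,\mbox{ for every }A\in\A.
\end{equation}
The function
$$\Psi(\xi)=g(\xi)+Kt\,h(\xi)-2m|\xi|^2$$
is upper semicontinuous on $\overline B_1$. Outside $O$, the boundary of $B_1$ included, we have $\Psi\leq m/2+2Kt$. On the other hand $\Psi(0)\geq m-2Kt>m/2+2Kt$. Hence $\Psi$ attains its maximum at a point of $O$. We test the subsolution $v$ there with the smooth function $w(\cdot+z')-Kt\,h+2m|\xi|^2$, and we find $A\in\A$ such that
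$$0\leq\Lop_Aw(\cdot+z')-Kt\,\Lop_Ah+4m\Tr A.$$
The first term is non-positive for every $A$. By \eqref{compop} the right side is then at most $-8Tm+4Tm<0$, a contradiction.
\end{proof}

\section{Examples and further comments}\label{excom}

The number $\beta$ is a degenerate relative of the scaling exponent of a fundamental solution \cite{ASS}. It can often be read from a trace condition like the one of Landis. Given a singular $A\in\A$, we write $V$ for its range, $W$ for its kernel, $P_W$ for the orthogonal projection onto $W$, and $\Tr_WB=\Tr(P_WB)$. For a unit vector $e\in W$ we put
$$\kappa(A,e)=\sup\left\{\frac{\langle Be,e\rangle}{\Tr_WB}\,:\,B\in\A,\ \Tr_WB>0\right\}\in[0,1],$$
with $\sup\emptyset=0$. If $d=|P_Wx|>0$ and $e=P_Wx/d$, then
\begin{equation}\label{rad}
\Lop_Bd^p=p\,d^{p-2}\big(\Tr_WB-(2-p)\langle Be,e\rangle\big).
\end{equation}

\begin{lem}\label{kato}
\emph{(i)} If $\kappa(A,e)\geq\kappa>\frac12$ for all such $A$ and $e$, then $\beta\geq2-1/\kappa$.

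\emph{(ii)} If for one singular $A$ we have $\kappa(A,e)\leq\kappa$ for all $e$, where $\kappa>0$, then $d^p$ is a profile for every $p\in(0,1]$ with $p\geq2-1/\kappa$.
\end{lem}

\begin{proof}
For (i), let $\phi$ be a profile associated with $A$, of degree $p<\gamma<2-1/\kappa$. The matrix $A$ is singular, since $\phi$ is not constant. The function $\phi_s-\e d^\gamma$ is invariant along $V$ and tends to $-\infty$ as $d\to\infty$, so it has a maximum. At a point where $d>0$, formula \eqref{rad} provides $B$ with $\Lop_Bd^\gamma<0\leq\Lop_B\phi_s$. The maximum is therefore attained on $V$, that is, $\phi_s\leq\phi_s(0)+\e d^\gamma$. Letting $\e\to0$ and then $s\to0$ we get $\phi\leq0$, which is impossible.

For (ii), the computation leading to \eqref{rad} shows that $(d^2+\e)^{p/2}$ is $\A$-subharmonic, and we let $\e\to0$.
\end{proof}

\begin{ex}
Let $\A$ consist of the matrices with eigenvalues in $[1,\Lambda]$ and of one orthogonal projection with kernel of dimension $l\geq1$. Then $\kappa=\Lambda/(\Lambda+l-1)$ and $\beta=\left(1-\frac{l-1}{\Lambda}\right)^+$. So every value in $[0,1]$ occurs.

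Let $\A$ consist of the projections onto the coordinate $k$-planes, $1\leq k<n$. A profile is independent of $k$ variables, and therefore convex in each of the others. It is then locally Lipschitz, and $\beta=1$.

For the projections onto the complex $k$-planes of $\C^m$, $1\leq k<m$, we have $\kappa\leq\frac12$, so $\beta=0$.
\end{ex}

We turn to rotation invariant operators. They include $\Pk$, for which $\A$ is the set of orthogonal projections of rank $k$. Here the endpoint exponent follows from a separate argument, the doubling of variables of Ishii and Lions \cite{IL} with a slightly tilted reflection.

\begin{teo}\label{rot}
Suppose that $\A$ is invariant under orthogonal conjugation and that $0\notin\A$. Then $\beta(\A)=1$. Moreover, when $\eta=0$, estimate \eqref{holder} holds with $\gamma=1$.
\end{teo}

\begin{proof}
Given $A$ and $e\in W$, we conjugate $A$ by the reflection exchanging $e$ with a unit eigenvector in $V$. This shows that $\kappa(A,e)=1$, whence $\beta=1$.

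Let $w\in\K(B_2;0,1,1)$ with $|w|\leq1$, and let $x_0\in B_1$. Put $\omega(r)=r-\frac25r^{5/4}$. We claim that, for a large structural $L$,
$$w(x)-w(y)\leq L\omega(|x-y|)+8|x-x_0|^2+8|y-x_0|^2\qquad\forall\,x,y\in\overline B_{1/2}(x_0).$$
Taking $x=x_0$ or $y=x_0$ then gives the Lipschitz bound.

If the claim is false, the difference of the two sides has a positive maximum at an interior pair, with $0<r=|x-y|\leq4/L$. Put $e=(x-y)/r$ and
$$Z=\omega''(r)\,e\otimes e+\frac{\omega'(r)}{r}(I-e\otimes e).$$
The theorem on sums (\cite{CIL}, Theorem 3.2) gives matrices $X,Y$ with $F(X)\geq-L-9$, $F(Y)\leq L+9$, and
$$\langle Xa,a\rangle-\langle Ya',a'\rangle\leq L\langle Z(a-a'),a-a'\rangle+17(|a|^2+|a'|^2)\qquad\forall\,a,a'\in\R^n.$$
Choose $A\in\A$ with $F(X)=\Tr(AX)$. For a unit vector $\xi$ let $Q=I-2\xi\otimes\xi$. We take $a'=Qa$ and sum over the columns $a$ of $A^{1/2}$. Since $QAQ\in\A$, we obtain
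$$-2L-18\leq F(X)-F(Y)\leq4L\langle A\xi,\xi\rangle\langle Z\xi,\xi\rangle+34\Tr A.$$
Let $\nu$ be a unit eigenvector for the largest eigenvalue of $A$, with $\langle\nu,e\rangle\geq0$. This eigenvalue is at least $\lambda=\min_{B\in\A}\|B\|>0$. We take $\xi=(e+\theta\nu)/|e+\theta\nu|$, where $\theta>0$ and $\theta^2=r^{1/4}/32$. Then
$$\langle A\xi,\xi\rangle\geq\frac{\lambda\theta^2}{4},\qquad\langle Z\xi,\xi\rangle\leq-\frac{1-\theta^2}{8}r^{-3/4}+\frac{\theta^2}{r}\leq-\frac{r^{-3/4}}{16}.$$
Hence $\lambda Lr^{-1/2}/512\leq2L+18+34\Tr A$. As $r\leq4/L$, this fails for large $L$.
\end{proof}

\begin{cor}
Let $1\leq k\leq n$. Let $\Omega$ be a bounded convex domain, and suppose that each $y\in\de\Omega$ lies on the boundary of a ball $B_{R_0}(c_y)\supset\Omega$, with $R_0$ fixed. For $g\in C(\overline\Omega)$, the solution of
$$\Pk(D^2w)=-g\quad\mbox{in }\Omega,\qquad w=0\quad\mbox{on }\de\Omega$$
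is Lipschitz in $\overline\Omega$, with constant at most $C\|g\|_\infty$. Furthermore, there are $\mu>0$ and a Lipschitz function $\varphi$, positive in $\Omega$ and zero on $\de\Omega$, such that $\Pk(D^2\varphi)+\mu\varphi=0$.
\end{cor}

\begin{proof}
The comparison principle holds, since adding $\e|x|^2$ makes a subsolution strict. Perron's method with the barriers $\pm\|g\|_\infty(R_0^2-|x-c_y|^2)/2k$ gives a unique solution $w=Sg$ (see also \cite{BGI}), and $|w|\leq C\|g\|_\infty\dist(\cdot,\de\Omega)$. Theorem \ref{rot}, applied in the balls $B_{\dist(x,\de\Omega)}(x)$, yields the global Lipschitz bound. Thus $S$ is compact on $C(\overline\Omega)$. By comparison it is also continuous and order preserving.

For $0<\e<1$, Schauder's theorem gives a fixed point $\varphi_\e$ of the map $g\mapsto S(g+\e)/\|S(g+\e)\|_\infty$ on $\{0\leq g\leq1\}$. It satisfies $\|\varphi_\e\|_\infty=1$ and $\Pk(D^2\varphi_\e)=-\mu_\e(\varphi_\e+\e)$ for some $\mu_\e>0$. Since $\Pk(M)\geq\frac kn\Tr M$, the function $\varphi_\e$ is superharmonic, hence positive. We touch it from below by a multiple of the first Dirichlet eigenfunction of the Laplacian in a ball $B\Subset\Omega$, and we get $\mu_\e\leq\frac kn\lambda_1(B)$. So the $\varphi_\e$ are uniformly Lipschitz, and a subsequence of $(\mu_\e,\varphi_\e)$ converges to a solution $(\mu,\varphi)$ with $\|\varphi\|_\infty=1$. Then $\mu>0$ by comparison, and $\varphi>0$ by superharmonicity.
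\end{proof}

Our last examples are the calibrated geometries. When $\A$ consists of the projections onto the calibrated planes, $F(D^2w)=0$ is the equation studied in \cite{HL2,HL3}, written for $u=-w$. We recall some facts from \cite{HL1}, Chapters III and IV.
\begin{itemize}
\item[$\cdot$] The special Lagrangian planes of $\C^m$ are the images under $SO(m)$ of the planes $\operatorname{diag}(e^{i\theta_1},\ldots,e^{i\theta_m})\R^m$ with $\sum\theta_j\in2\pi\mathbb{Z}$. For $m=3$ they are associative in $\R^7=\R\oplus\C^3$, and for $m=4$ they are Cayley.
\item[$\cdot$] The associative planes of $\R^7$ ($r=2$) and the Cayley planes of $\R^8$ ($r=3$) are the $(r+1)$-planes closed under an $r$-fold cross product $\Pi$. This is a multilinear map whose value is orthogonal to its arguments and has length $|a_1\wedge\cdots\wedge a_r|$. The coassociative planes are the orthogonal complements of the associative ones.
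\item[$\cdot$] In each geometry the structure group, $SU(m)$, $G_2$ or $Spin(7)$, acts transitively on the pairs $(V,e)$ formed by a calibrated plane and a unit normal vector.
\end{itemize}

\begin{teo}\label{cal}
For the special Lagrangian planes of $\C^m$, $m\geq2$, we have $\beta=\frac{m-2}{m-1}$. For the associative and the coassociative planes $\beta=\frac12$, and for the Cayley planes $\beta=\frac23$. In all these cases, if $\beta>0$, the continuous solutions of $F(D^2w)=0$ satisfy \eqref{holder} with $\gamma=\beta$ and $f=0$. The solution $-\dist(x,V)^\beta$, with $V$ calibrated, shows that this is optimal.
\end{teo}

\begin{proof}
\emph{The value of $\beta$.} We put $m=3$ in the associative and coassociative cases, and $m=4$ in the Cayley case. By Lemma \ref{kato} it suffices to show that $\kappa(A,e)=\frac{m-1}m$.

In the special Lagrangian case take $V=\R^m$. The compression to $W=i\R^m$ of the projection onto the plane with angles $\theta_j$ is $\operatorname{diag}(\sin^2\theta_j)$. We have $|\sin\theta_1|\leq\sum_{j\geq2}|\sin\theta_j|$, so $\sin^2\theta_1\leq\frac{m-1}m\sum_j\sin^2\theta_j$ by the Cauchy-Schwarz inequality. The same holds for the other indices, and thus $\kappa\leq\frac{m-1}m$.

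In the remaining cases $r=m-1$. Let $E$ and $E'$ be two $(r+1)$-planes closed under $\Pi$, and let $a_0,\ldots,a_r$ be any orthonormal basis of $E$. Then $a_0=\pm\Pi(a_1,\ldots,a_r)$. Replacing the arguments one at a time by their projections onto $E'$, we get $\dist(a_0,E')\leq\sum_{j\geq1}\dist(a_j,E')$. Consequently
$$\|P_{E'^\perp}P_E\|^2\leq\tfrac{m-1}{m}\Tr(P_{E'^\perp}P_E).$$
We apply this with $B=P_E$ and $W=E'^\perp$, or in the coassociative case with $B=P_{E'^\perp}$ and $W=E$. Again $\kappa\leq\frac{m-1}m$.

For the opposite inequality we use the special Lagrangian planes with angles $(-(m-1)t,t,\ldots,t)$, or their orthogonal complements in the coassociative case. By transitivity, for every $(A,e)$ and every small $\theta>0$ they provide $B\in\A$ with
\begin{equation}\label{tilt}
\langle Be,e\rangle=\theta,\qquad0\leq\Tr_WB-\tfrac{m}{m-1}\theta\leq C_1\theta^2.
\end{equation}
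Hence $\kappa=\frac{m-1}m$, that is, $2-\beta=\frac m{m-1}$.

\emph{The endpoint.} Now $0<\beta<1$. The average of $\A$ over the structure group is a multiple of the identity, so Section \ref{mais} applies. We show that \eqref{bar} holds with exponent $\beta$ if the barrier is built with the more singular kernel $G_1$. The proof of Theorem \ref{two} uses only \eqref{bar} and the bound $\int G_\gamma\leq1$. It then applies with $\gamma=\beta$ and $v=w$, which gives the theorem.

So let $u$ be as in Lemma \ref{BAR}, with $x=0$, $u(0)=0$ and
$$\sup_{B_1}|u|+\Lop_A(G_1*u)(0)\leq1.$$
Choose $a>0$ with $1-2an>\beta$. Then choose $\gamma<\beta$ such that $(1+a)\gamma>\beta$ and $a+(1-a)\gamma>\beta$. Since $G_\gamma\leq G_1$, Lemma \ref{BAR} gives $u(z)\leq C|z|^\gamma$. By \eqref{mass} we also have $\int_{B_s}\Lop_Au\leq Cs^{n-1}$.

Let $z\in V$ with $0<|z|\leq r_0$, where $r_0$ is small and structural. Put $t=|z|^{1+a}$ and $R=|z|^{1-a}$. The operator $\Lop_A$ is the Laplacian of $V$, and on $V\cap B_R$ we have
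$$0\leq\Lop_Au_t\leq Ct^{-n}R^{n-1},\qquad u_t\leq C_2R^\gamma,\qquad0\leq u_t(0)\leq Ct^\gamma.$$
We apply the Harnack and gradient estimates for the Poisson equation on $V$ to the non-negative function $C_2R^\gamma-u_t$. They give
$$u(z)\leq u_t(z)\leq Ct^\gamma+C|z|\big(R^{\gamma-1}+(R/t)^n\big)\leq C|z|^{\beta+2\sigma}$$
for some $\sigma>0$ with $\beta+2\sigma<1$.

To leave $V$, we compare $u$ in $\overline B_{r_0}$ with
$$\Phi(z)=K\big(2d^\beta-d^{\beta+\sigma}\big)+C_3|z|^{\beta+2\sigma},\qquad d=|P_Wz|.$$
We fix $C_3$ so that $u\leq\Phi$ on $V$ and on $\de B_{r_0}$. At a point with $d>0$, take $B$ as in \eqref{tilt} with $e=P_Wz/d$ and $\theta=cd^\sigma$, where $c$ is small. By \eqref{rad},
$$\Lop_B\big(2d^\beta-d^{\beta+\sigma}\big)\leq2C_1\theta^2d^{\beta-2}-\beta\sigma\theta\,d^{\beta+\sigma-2}\leq-\tfrac12c\beta\sigma\,d^{\beta+2\sigma-2}.$$
Moreover $\Lop_B|z|^{\beta+2\sigma}\leq n\,d^{\beta+2\sigma-2}$. For a large structural $K$ we thus have $\Lop_B\Phi<0\leq\Lop_Bu$ at that point, and $u-\Phi$ cannot have a positive maximum. Hence $u(z)\leq\Phi(z)\leq C|z|^\beta$ in $B_{r_0}$. For $r_0\leq|z|\leq\frac12$ this bound is trivial.
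\end{proof}

We close with two comments. First, suppose that the set of matrices depends continuously on $x$, as it does in local coordinates on a manifold with one of the structures above. Then \eqref{CL} holds near any point $x_0$ with $\A=\A(x_0)$ and with $\eta$ as small as we wish. The solutions are therefore $C^{0,\gamma}$ near $x_0$ for every $\gamma<\beta(\A(x_0))$.

Second, the constants $\eta$ and $C$ in Theorem \ref{main} come from compactness arguments and are not explicit, unlike the Landis condition in \cite{T}. For a general $\A$ we do not know whether the exponent $\beta(\A)$ itself is attained.

\end{document}
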